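# Identification and Learning of Locally Sampled Distributions: A Threshold at Locality Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** A distribution on $n$ bits is $d$-local if every coordinate is a function of at most $d$ hidden, independent, unbiased bits. Such distributions can be learned efficiently when all gates are small ORs or all gates are parities. However, both methods fail once the two kinds of gate are mixed, even for $d=2$. In this paper, we determine the localities at which efficient learning is possible. Every 2-local distribution can be learned exactly, in polynomial time, from an optimal $\Theta(n)$ samples, with no condition on the wiring or the gates. Assuming that learning parity with noise is hard, no polynomial-time algorithm learns 3-local distributions to total variation error $0.99$, even if it may output an arbitrary sampler. The same holds at locality two when each hidden variable carries three bits. As an application, distinct 2-local distributions are at distance at least $1/128$, and equality of two 2-local samplers is decidable in polynomial time.

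## 1 Introduction

A generative model produces its observations by applying a simple map to hidden random seeds. Kearns et al. (1994) formalized the associated learning problem: from independent observations alone, construct a sampler whose law is close to the unknown one. Among the simplest models are the $d$-local samplers, in which each output bit reads at most $d$ seed bits. For constant $d$, these are the $\mathsf{NC}^0$ circuits.

The expressive power of local samplers has been studied at length (Viola, 2012; Kane et al., 2024). Less is known about learning them. Kearns et al. (1994) gave exact algorithms for one layer of small OR gates on unnegated seeds, and for one layer of parity gates. Kane et al. (2025) classified the symmetric local distributions and drew consequences for learning. Watson (2015) showed how to decide whether a given 2-local circuit has independent or exchangeable outputs.

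Hardness of learning a sampler is usually derived from cryptography (Kearns et al., 1994; De et al., 2015; Risteski and Vuong, 2026), and the encodings of Applebaum et al. (2006) bring many cryptographic constructions down to locality four. For pseudorandom generators the threshold is known. They exist at locality three if decoding random linear codes is hard (Applebaum et al., 2009), and they do not exist at locality two (Cryan and Miltersen, 2001). Neither fact settles the learning problem. The attacks at locality two use the wiring, which a learner does not see, and the output of a known pseudorandom generator is easy to sample. To our knowledge, the learnability of general 2-local distributions has remained open, and with it the location of the threshold.

In this paper, we show that the threshold lies between two and three. The main obstacle at locality two is that dependence can travel along a hidden path of parity gates, so that no marginal of bounded order reveals it. We remove it by conditioning in both directions. Conditioning on at most three conjunctions being true turns the hidden paths into linear equations, which can be learned. Conditioning on all the parities leaves a system of conjunctions, which we show how to sample from its third moments.

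Section 2 sets up the problem and explains why the classical methods fail. Section 3 treats identification, then sampling and estimation, and then hardness. Section 4 applies the results to the comparison of samplers, and Section 5 lists what remains open. All proofs are in the Supplementary Material.

## 2 Review of classical methods for local samplers

Let $s=(s_1,\dots,s_m)$ be uniform on $\{0,1\}^m$, and let $Y=f(s)\in\{0,1\}^n$. The law of $Y$ is *$d$-local* if each $Y_e$ depends on at most $d$ seeds. A seed may be read by any number of outputs. Sums of bits are taken modulo two, and a *literal* is a bit or its negation.

A learner receives independent copies of $Y$ and outputs a *sampler*, which is a Boolean circuit fed with unbiased bits. Its error is the total variation distance between the sampler's law and that of $Y$. Learning is *exact* if this distance is zero. Our positive results use only the following condition.

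**Assumption 1 (Locality two).** The law of $Y$ is 2-local.

**Remark 1.** One cannot also ask for exact point probabilities. As Kearns et al. (1994) observed, computing them is #P-hard for OR gates. With one OR gate for each edge of a graph, the probability that all outputs equal one is proportional to the number of vertex covers.

A function of two bits with mean $0$, $1/2$ or $1$ is affine. One with mean $1/4$ is a conjunction of two literals, and one with mean $3/4$ is the negation of such a conjunction. We negate all outputs of mean $3/4$. Let $X$ be the vector of affine outputs, and let $J$ index the remaining outputs, which are now conjunctions.

The classical methods treat these two parts separately. For OR gates, low-order moments count the seeds that a few gates read together, and the wiring is rebuilt from these counts. For parities, low-order moments may reveal nothing. The outputs $s_1+s_2,\ s_2+s_3,\ \dots,\ s_n+s_1$ are uniform on the strings of even weight (Babai, 1987; Boppana and Lagarias, 1987), so any $n-1$ of them are independent. Here Gaussian elimination succeeds instead. A mixed circuit can defeat both methods.

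**Example 1.** With seeds $a,b,s_0,\dots,s_r$, let
$$Y_1=a\wedge s_0,\qquad Y_2=b\wedge s_r,\qquad X_i=s_{i-1}+s_i\quad(1\le i\le r).$$
Every proper subset of the outputs is independent, and the outputs satisfy no linear equation. Yet $Y_1=Y_2=1$ forces $X_1+\dots+X_r=0$, so the law is at constant distance from the product of its marginals. In a larger circuit, the learner does not know which parities form the path.

## 3 A conditioning approach to local samplers

### 3.1 Identification from triples of outputs

Example 1 suggests looking for linear equations that hold when a few conjunctions are true. For $T\subseteq J$, define
$$A_T=\{Y_e=1\text{ for all }e\in T\},\qquad \pi_T=P(A_T).$$
Let $Z_T$ be the set of values that $X$ takes on $A_T$, so that $Z_\emptyset$ is the support of $X$. The *signature* of the law consists of the means of the original outputs and the pairs $(\pi_T,Z_T)$ for $|T|\le3$.

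The event $A_T$ is empty or is a subcube of the seed space. In the second case, $Z_T$ is an affine subspace and $X$ is uniform on it given $A_T$. The signature therefore has a description of polynomial size. By Bayes' rule, for $x\in Z_\emptyset$,
$$
P(A_T\mid X=x)=\begin{cases}\pi_T\,|Z_\emptyset|/|Z_T|,&x\in Z_T,\\ 0,&x\notin Z_T.\end{cases}\tag{1}
$$

Call a random vector a *conjunction system* if each coordinate is a constant, a literal, or a conjunction of two literals, in a common family of independent unbiased variables. Its *moments* $\mu(T)$ are the probabilities that all coordinates in $T$ equal one.

**Lemma 1.** *Under Assumption 1, for every $x\in Z_\emptyset$, the conditional law of $(Y_e)_{e\in J}$ given $X=x$ is that of a conjunction system.*

**Lemma 2.** *The law of a conjunction system is an explicit function of its moments $\mu(T)$ with $|T|\le3$.*

Equation (1) supplies exactly these moments. This gives the following result, proved with the two lemmas in Section A.

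**Theorem 1 (Identification).** *Two 2-local laws are equal if and only if they have the same signature.*

**Remark 2.** Pairs would not suffice. The triangle $(a\wedge b,\ b\wedge c,\ a\wedge c)$ and the star $(a\wedge b,\ a\wedge c,\ a\wedge d)$ have the same pairwise marginals, but their third moments are $1/8$ and $1/16$. This is the exceptional pair in the theorem of Whitney (1932) on line graphs.

### 3.2 Exact sampling and estimation

Theorem 1 does not yet give a sampler, because the formula behind Lemma 2 has exponentially many terms. Nor does it identify the wiring. For example, two conjunctions that are never true together may share one variable or two. We therefore identify one variable at a time, draw its value, and update the moments.

Suppose that we are given the moments of order at most three of a conjunction system. We write $\mu(e,e')$ for $\mu(\{e,e'\})$, and similarly for other small sets. Repeat the following steps.

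1. **Clean.** Record and delete each constant coordinate, that is, each $e$ with $\mu(e)\in\{0,1\}$. If distinct $e,e'$ satisfy $\mu(e)=\mu(e')=\mu(e,e')$, record $e'$ as a copy of $e$ and delete it. For the remaining coordinates, write $e\sim e'$ if $\mu(e,e')\ne\mu(e)\mu(e')$. In particular, $e\sim e$.

2. **Look for a star.** This is a triple $e_1,e_2,e_3$ with single moments $1/4$, pair moments $1/8$ and triple moment $1/16$. If one exists, let
$$E=\{e: e\sim e_1,\ e\sim e_2,\ e\sim e_3\}.$$
Call $e\in E$ positive if $\mu(e,e_i)>0$ for some $i$, and negative otherwise. Go to Step 4.

3. **Look for a path.** This is a quadruple with $e_1\sim e_2\sim e_3\sim e_4$ and $e_1\not\sim e_3$, $e_1\not\sim e_4$, $e_2\not\sim e_4$. If none exists, go to Step 5. Otherwise let
$$E=\{e:e\sim e_2,\ e\sim e_3\}\setminus\{e:e\sim e_1,\ e\sim e_4\}.$$
Call $e\in E$ with $e\not\sim e_1$ positive if $\mu(e,e_2)>0$, and negative otherwise. This assigns a sign to $e_3$. Give each other $e\in E$ the sign of $e_3$ if $\mu(e,e_3)>0$, and the opposite sign otherwise.

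4. **Toss a coin.** With probability $1/2$, declare the positive members of $E$ *satisfied* and the negative members *killed*. Otherwise do the reverse. For $|T|\le 3$, replace $\mu(T)$ by
$$
\mu'(T)=\begin{cases}0,&T\text{ contains a killed coordinate},\\ 2\mu(T),&T\text{ meets }E\text{ and contains no killed coordinate},\\ \mu(T),&T\cap E=\emptyset.\end{cases}\tag{2}
$$
Return to Step 1.

5. **Finish.** Compute the law of each connected component of $\sim$ by Lemma 2, and sample the components independently. Fill in the recorded constants and copies, and stop.

In Section B we show that $E$ is always the set of coordinates that involve one particular variable, and that the components in Step 5 have bounded size. To sample a 2-local law, we draw $x$ uniformly from $Z_\emptyset$, run the procedure on the moments (1), and undo the negations of Section 2.

**Theorem 2 (Exact sampling).** *Given the signature of a 2-local law, this algorithm runs in time polynomial in $n$ and returns a draw from exactly that law.*

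It remains to estimate the signature. Each mean and each $\pi_T$ with $|T|\le3$ is a multiple of $1/64$, so we round the empirical frequencies to this grid. We estimate $Z_T$ by the affine hull of the observed values of $X$ among the samples in $A_T$. The following theorem is proved in Section C.

**Theorem 3 (Learning at locality two).**

*(a) There are an absolute constant $C$ and an algorithm with the following property. Under Assumption 1, given $\lceil C\{n+\log(1/\delta)\}\rceil$ samples, it runs in polynomial time and, with probability at least $1-\delta$, outputs a sampler with exactly the law of $Y$.*

*(b) Any learner that has error less than $1/4$ with probability at least $1/2$ for every 2-local law needs at least $n-2$ samples.*

### 3.3 Larger locality and larger seeds

Lemma 1 depends on the fact that a parity of two bits merges two hidden variables into one. It fails for parities of three bits, and for seeds that hold several bits. Both extensions are intractable under the usual decisional form of learning parity with noise (Blum et al., 1993).

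**Assumption 2 (Learning parity with noise).** Let $\sigma$ be uniform on $\mathbb F_2^\lambda$. Consider an oracle that returns independent pairs $(r,\langle r,\sigma\rangle+\eta)$, with $r$ uniform and $\eta\sim\mathrm{Bernoulli}(1/4)$. No probabilistic polynomial-time algorithm distinguishes it, with non-negligible advantage, from an oracle that returns uniform pairs.

**Theorem 4 (Hardness).** *Under Assumption 2, no polynomial-time learner achieves error at most $0.99$, with probability at least $1/2$, on every law in either of the following classes:*

*(a) the 3-local laws;*

*(b) the laws in which each output depends on at most two seeds, the seeds being independent and uniform on $\{0,1\}^3$.*

The difficulty is that the learner may return any circuit, and a reduction that does not know the secret has no obvious way to check that circuit. We let the secret depend on a random tag, as in the message authentication codes of Kiltz et al. (2011). The partitioning method of Waters (2005) then lets the reduction check outputs on a small hidden set of tags. Section D gives the proof.

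## 4 Application: comparing two samplers

Given two circuits, one may ask whether they generate the same distribution. At locality two the signature answers this question, as we prove in Section E.

**Corollary 1.** *Two distinct 2-local laws are at total variation distance at least $1/128$. Whether two given 2-local circuits have the same output law can be decided in deterministic polynomial time.*

The gap does not depend on $n$. Hence a 2-local circuit that approximates a 2-local law to within less than $1/128$ generates it exactly.

The corollary also covers the two properties considered by Watson (2015), although his algorithms are faster. Independence is equality with the product of the marginals, which is 2-local. Exchangeability is equality with the $n-1$ laws obtained by transposing adjacent outputs.

## 5 Discussion

We have shown that, under Assumption 2, the class of $d$-local distributions is learnable in polynomial time if and only if $d\le2$. The positive half is unconditional and exact, and it uses the optimal number of samples up to a constant factor.

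Several questions remain. First, our sampler is not itself a 2-local circuit, and we do not know whether such a circuit can be found efficiently. Second, the constant in Step 5 is very large, and we have made no attempt to reduce it. Third, Gaussian elimination does not tolerate corrupted observations, so the algorithm needs the model to hold exactly. Fourth, our results do not cover locality two with biased seeds, or with uniform seeds that take between three and seven values.

## Supplementary Material

### A Proofs of Lemmas 1 and 2 and Theorem 1

*Proof of Lemma 1.* The event $X=x$ is a consistent system of equations of the forms $s_u=c$ and $s_u+s_v=c$. Join $u$ and $v$ when an equation of the second form is present. Within a connected component, each seed equals a fixed representative or its negation. The representative is constant if the component has an equation of the first form, and is unconstrained otherwise.

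Given $X=x$, the seeds are uniform on the solution set, so the unconstrained representatives are independent and unbiased. Each $Y_e$ with $e\in J$ is a product of two factors, each of which is a constant or a literal in these representatives. ∎

*Proof of Lemma 2.* Let $V_e$ be the set of variables on which coordinate $e$ depends, so that $|V_e|\le2$. Fix $T$. If a subset of $T$ of size one or two has moment zero, then $\mu(T)=0$.

Otherwise no coordinate in $T$ is identically zero, and no variable occurs in $T$ with both signs. Then
$$\mu(S)=2^{-\left|\bigcup_{e\in S}V_e\right|}\qquad\text{for all }S\subseteq T.\tag{3}$$
The given moments determine the sizes of the unions of at most three of the sets $V_e$, $e\in T$. By inclusion–exclusion, they determine the sizes of the intersections of at most three. For any nonempty $S\subseteq T$,
$$\Big|\bigcap_{e\in S}V_e\Big|=\min_{S'\subseteq S,\ 1\le|S'|\le3}\Big|\bigcap_{e\in S'}V_e\Big|.$$
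To see this, start from any one of the sets. It has at most two elements outside the full intersection, and each is removed by intersecting with one more set.

Thus all intersection sizes are determined. Inclusion–exclusion gives $|\bigcup_{e\in T}V_e|$, and (3) gives $\mu(T)$. Finally, the probability that the coordinates equal to one are exactly those in $S$ is $\sum_{T\supseteq S}(-1)^{|T\setminus S|}\mu(T)$. ∎

*Proof of Theorem 1.* The signature is a function of the law. Conversely, the means determine $J$ and the outputs to be negated, and $X$ is uniform on $Z_\emptyset$. By (1) and the two lemmas, the signature determines the conditional law of the other outputs given each value of $X$. ∎

### B Proof of Theorem 2

Consider a conjunction system with $N\le n$ coordinates. It involves at most $2N$ variables.

*Step 1.* The equalities $\mu(e)=\mu(e')=\mu(e,e')$ hold exactly when the two coordinates are equal as functions. After cleaning, the coordinates are therefore distinct and nonconstant, and
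$$e\sim e'\iff V_e\cap V_{e'}\neq\emptyset.\tag{4}$$
Indeed, coordinates on disjoint sets of variables are independent. If the sets meet, then either $\mu(e,e')=0$ or $\mu(e,e')=2^{-|V_e\cup V_{e'}|}>\mu(e)\mu(e')$.

We claim that whenever Step 2 or Step 3 succeeds, there is a variable $a$ such that $E=\{e:a\in V_e\}$, and two members of $E$ receive the same sign exactly when they contain the same literal of $a$.

*Step 2.* By (3), the three sets $V_{e_i}$ have size two, their pairwise intersections have size one, and their union has size four. Their common intersection therefore has size $4-6+3=1$. So $V_{e_i}=\{a,b_i\}$ with $b_1,b_2,b_3$ distinct. The three coordinates contain the same literal of $a$, because their joint moment is positive.

If $a\in V_e$, then $e\in E$ by (4). If $a\notin V_e$, then membership in $E$ would require $V_e\supseteq\{b_1,b_2,b_3\}$, which is impossible.

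If $e$ contains the opposite literal of $a$, then $\mu(e,e_i)=0$ for all $i$. If it contains the same literal, it can conflict with $e_i$ only through $b_i$, and hence for at most one $i$. This proves the claim for a star.

*Step 3.* The set $V_{e_2}$ meets the disjoint sets $V_{e_1}$ and $V_{e_3}$. Thus $V_{e_2}=\{b,a\}$ with $b\in V_{e_1}$ and $a\in V_{e_3}$. The set $V_{e_3}$ also meets $V_{e_4}$, which is disjoint from $V_{e_2}$. Thus $V_{e_3}=\{a,c\}$ with $c\in V_{e_4}$. The sets $V_{e_1}$ and $V_{e_4}$ are disjoint, and neither contains $a$.

If $a\in V_e$, then $e\sim e_2$ and $e\sim e_3$. The other variable of $e$, if there is one, cannot lie in both $V_{e_1}$ and $V_{e_4}$, so $e\in E$. If $a\notin V_e$ but $e\sim e_2$ and $e\sim e_3$, then $V_e=\{b,c\}$. In that case $e\sim e_1$ and $e\sim e_4$, so $e\notin E$.

Now let $e\in E$. If $e\not\sim e_1$, then $b\notin V_e$ and $V_e\cap V_{e_2}=\{a\}$. So $\mu(e,e_2)>0$ exactly when $e$ and $e_2$ contain the same literal of $a$. If $e\sim e_1$, then $e\not\sim e_4$, so $V_e\cap V_{e_3}=\{a\}$ and the same argument applies with $e_3$. This proves the claim for a path.

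*Step 4.* By the claim, the coin selects a value of $a$ with the correct probability. Given this value, the coordinates form a conjunction system with fewer variables.

Its moments are given by (2). A killed coordinate is zero. If $T$ meets $E$ and has no killed member, then the event that all its coordinates equal one implies the selected value of $a$, so conditioning doubles its probability. If $T\cap E=\emptyset$, the event is independent of $a$. Each round removes a variable, so there are at most $2N$ rounds.

*Step 5.* Suppose that a literal occurs in six coordinates. At least five of these have a second literal, and the second literals are distinct, so they involve at least three different variables. Three such coordinates form a star.

As no star exists, each literal occurs in at most five coordinates and each variable in at most ten. By (4), each coordinate has at most $18$ neighbors other than itself. As no path exists, no two coordinates are at distance exactly three in the graph of $\sim$. Each component therefore has at most $1+18+18\cdot17=325$ coordinates.

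Different components use disjoint variables and are independent. Lemma 2 gives the law of each in constant time. A component with $k$ coordinates has probabilities that are multiples of $2^{-2k}$, so it can be sampled exactly with $2k$ unbiased bits.

By induction on the number of variables, the procedure samples the conjunction system exactly. Each round takes $O(N^4)$ operations on moments. The theorem follows from Lemma 1 and (1), since sampling from $Z_\emptyset$ and evaluating (1) require only linear algebra over $\mathbb F_2$. ∎

### C Proof of Theorem 3

*(a)* Let $M$ be the number of samples. By Hoeffding's inequality, a given mean or $\pi_T$ is rounded incorrectly with probability at most $2\exp(-2M/128^2)$.

Fix $T$ with $|T|\le3$. If $\pi_T=0$, the estimate of $Z_T$ is empty and correct. Otherwise $\pi_T\ge1/64$, and the estimate is contained in $Z_T$. If $Z_T$ is a point, the estimate fails with probability at most $(1-1/64)^M$.

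If $Z_T$ has positive dimension, failure means that the observed values all lie in one of its fewer than $2^{n+1}$ affine hyperplanes. For a fixed hyperplane, each sample has probability $\pi_T/2\ge1/128$ of lying in $A_T$ with $X$ outside that hyperplane. So the estimate fails with probability at most $2^{n+1}e^{-M/128}$.

There are $O(n^3)$ quantities to estimate. For $C$ large enough, the whole signature is therefore correct with probability at least $1-\delta$. We output the algorithm of Theorem 2, with the estimated signature built in, as a circuit of polynomial size.

*(b)* For $\sigma\in\mathbb F_2^{n-1}$, let $P_\sigma$ be the law of $(x,\langle x,\sigma\rangle)$ with $x$ uniform. It is 2-local: use the cycle from Section 2 on the last coordinate and the support of $\sigma$, and fresh seeds elsewhere.

These $2^{n-1}$ laws are at pairwise distance $1/2$. Hence the events $S_\sigma$, that the learner's output is at distance less than $1/4$ from $P_\sigma$, are disjoint. Each $P_\sigma$ has density at most two with respect to the uniform law $U$. Therefore
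$$2^{n-2}\le\sum_\sigma P_\sigma^{\otimes M}(S_\sigma)\le2^M\sum_\sigma U^{\otimes M}(S_\sigma)\le2^M,$$
where the probabilities include the learner's own randomness. ∎

### D Proof of Theorem 4

For an affine map $K:\mathbb F_2^\lambda\to\mathbb F_2^\lambda$, let $D_K$ be the law of
$$(v,R,y),\qquad y=R\,K(v)+\eta.$$
Here the *tag* $v\in\mathbb F_2^\lambda$ and the matrix $R\in\mathbb F_2^{\lambda\times\lambda}$ are uniform, the entries of $\eta$ are $\mathrm{Bernoulli}(1/4)$, and all are independent.

#### D.1 Local encodings

**Lemma 3.** *For each class in Theorem 4, there are laws $\widetilde D_K$ in that class on $O(\lambda^3)$ bits, a randomized map $\mathrm{Enc}$ and a deterministic map $\mathrm{Dec}$, such that $\mathrm{Enc}(D_K)=\widetilde D_K$ and $\mathrm{Dec}(\widetilde D_K)=D_K$. Both maps run in polynomial time and do not depend on $K$.*

*Proof.* Take as *base bits* the entries of $v$ and $R$, together with two bits $g_l,g_l'$ for each row $l$, and set $\eta_l=g_lg_l'$. Writing $K(v)_i=k_{i0}+\sum_jk_{ij}v_j$, we have
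$$y_l=\sum_{i,j}(k_{ij}R_{li})\,v_j+\sum_i(k_{i0}R_{li})\cdot1+g_lg_l'=\sum_{t=1}^wa_tb_t,$$
where $w=\lambda^2+\lambda+1$ and each $a_t$ and $b_t$ is a constant or a single base bit. Both encodings output $v$ and $R$, and then encode each $y_l$ with fresh seeds.

*(a)* We use the locality construction of Applebaum et al. (2006). Take seeds $m_1,\dots,m_w$ and $\rho_1,\dots,\rho_{w-1}$, and set $\rho_0=\rho_w=0$. Output
$$a_tb_t+m_t,\qquad m_t+\rho_{t-1}+\rho_t\qquad(1\le t\le w).$$
Each output reads at most three seeds, and the $2w$ outputs sum to $y_l$. Given the base bits, the outputs are an injective function of the $2w-1$ fresh seeds. They are therefore uniform among the strings with sum $y_l$. The map $\mathrm{Enc}$ draws such a string, and $\mathrm{Dec}$ takes its sum.

*(b)* Give each base bit its own seed. We mask each product in the manner of Beaver (1991). For a term $ab$, take two fresh seeds holding bits $(u,m,m')$ and $(u',m'')$, and output
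$$\alpha=a+u,\qquad\beta=b+u',\qquad bu+m,\qquad uu'+m',\qquad au'+m''.$$
The last three outputs sum to $ab+\alpha\beta+m+m'+m''$.

Number the $3w$ masks of the row as $m_1,\dots,m_{3w}$. Take further seeds holding bits $(c_t,\rho_t)$, with the convention $\rho_0=\rho_{3w}=0$, and output
$$m_t+c_t,\qquad c_t+\rho_{t-1}+\rho_t\qquad(1\le t\le3w).$$
Every output reads at most two seeds, and each seed holds at most three bits.

Given the base bits, the outputs $\alpha_t,\beta_t$ are independent and uniform. Given these as well, the other $9w$ outputs are an injective function of the remaining $9w-1$ fresh bits, and their sum is $y_l+\sum_t\alpha_t\beta_t$. They are therefore uniform subject to this sum, which again defines $\mathrm{Enc}$ and $\mathrm{Dec}$. ∎

#### D.2 New samples are hard to produce

Given $Q$ samples from $D_K$, call a triple $(v^*,R^*,y^*)$ *valid* if

- (i) $v^*$ differs from all $Q$ observed tags;
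- (ii) the rows of $R^*$ are distinct and nonzero;
- (iii) $y^*+R^*K(v^*)$ has Hamming weight at most $3\lambda/8$.

**Lemma 4.** *Let $\gamma>0$ be a constant and let $Q=Q(\lambda)\ge1$ be a polynomial. Under Assumption 2, no polynomial-time algorithm, given $Q$ samples from $D_K$ for uniform $K$, returns a valid triple with probability at least $\gamma$ for all large $\lambda$.*

*Proof.* Suppose that $F$ is such an algorithm. Choose $\kappa$ with $2Q\le2^\kappa<4Q$, so that $\kappa\le\lambda$ for large $\lambda$. Identify $\mathbb F_2^\lambda$ with the field of $2^\lambda$ elements, and $\mathbb F_2^\kappa$ with a linear subspace of it.

The distinguisher draws uniform affine maps $h:\mathbb F_2^\lambda\to\mathbb F_2^\kappa$ and $K_0:\mathbb F_2^\lambda\to\mathbb F_2^\lambda$. Let $\Gamma(v)$ be the matrix of multiplication by $h(v)$, a device also used by Agrawal et al. (2010). This matrix is affine in $v$. It is zero if $h(v)=0$ and invertible otherwise.

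The distinguisher draws uniform tags $v_1,\dots,v_Q$, and rejects if $h(v_q)=0$ for some $q$. Otherwise, for each $q$ it stacks $\lambda$ oracle answers into $(R_q',y_q')$ and sets
$$R_q=R_q'\,\Gamma(v_q)^{-1},\qquad y_q=R_qK_0(v_q)+y_q'.$$
It runs $F$ on the triples $(v_q,R_q,y_q)$. It accepts if $h(v^*)=0$, condition (ii) holds, and $y^*+R^*K_0(v^*)$ has weight at most $3\lambda/8$.

*Noisy parity oracle.* Put $K(v)=K_0(v)+\Gamma(v)\sigma$. This affine map is uniform and independent of $(h,\sigma)$. If no tag is a zero of $h$, then given the tags, the $R_q$ are uniform and $y_q=R_qK(v_q)+\eta_q$. Also, $K(v^*)=K_0(v^*)$ when $h(v^*)=0$.

Consider the ideal experiment in which $F$ receives true samples from $D_K$ and $h$ is drawn independently afterwards. The acceptance probability equals the probability, in this experiment, that (ii) and (iii) hold, $h(v^*)=0$, and $h(v_q)\neq0$ for all $q$. The values of $h$ at two distinct points are independent and uniform. Conditioning on a valid output, the acceptance probability is therefore at least
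$$\gamma\,2^{-\kappa}(1-Q2^{-\kappa})\ge2^{-\kappa}\gamma/2.$$

*Uniform oracle.* Now compare with the ideal experiment in which $F$ receives uniform triples, independent of $(h,K_0)$. Fix its output and suppose that (ii) holds. The event $h(v^*)=0$ has probability $2^{-\kappa}$, and $K_0(v^*)$ is uniform and independent of it.

Two distinct nonzero vectors over $\mathbb F_2$ are linearly independent. So the entries of $y^*+R^*K_0(v^*)$ are unbiased and pairwise independent, and its weight has mean $\lambda/2$ and variance $\lambda/4$. By Chebyshev's inequality, the weight is at most $3\lambda/8$ with probability at most $16/\lambda$. The acceptance probability is thus at most $2^{-\kappa}\cdot16/\lambda$.

For large $\lambda$, the advantage is at least $2^{-\kappa}\gamma/4\ge\gamma/(16Q)$. This contradicts Assumption 2. ∎

#### D.3 Completing the proof

Suppose that a learner as in Theorem 4 exists, and let $Q$ bound its number of samples. Given samples from $D_K$, apply $\mathrm{Enc}$, run the learner, draw once from its sampler, and apply $\mathrm{Dec}$. By Lemma 3, with probability at least $1/2$, the decoded sampler is within distance $0.99$ of $D_K$.

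Fix $K$ and the training samples. By a union bound and Hoeffding's inequality, a fresh draw from $D_K$ fails to be valid with probability at most
$$Q2^{-\lambda}+\lambda^22^{-\lambda}+e^{-\lambda/32}=o(1).$$
Our draw is therefore valid with probability at least $\tfrac12\{0.01-o(1)\}$, which exceeds $1/300$ for large $\lambda$. This contradicts Lemma 4. ∎

### E Proof of Corollary 1

Distinct laws have different signatures by Theorem 1. If their means differ, their distance is at least $1/4$. If the means agree and some $\pi_T$ differs, the distance is at least $1/64$.

Otherwise there is a set $T$ with $|T|\le3$, $\pi_T=\pi_T'\ge1/64$ and $Z_T\ne Z_T'$. By symmetry, assume that $Z_T\not\subseteq Z_T'$. Both sets are affine subspaces, so $Z_T'$ contains at most half of $Z_T$. The event $A_T\cap\{X\notin Z_T'\}$ then has probability at least $1/128$ under the first law and zero under the second.

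Given a circuit, its means and the subcubes $A_T$ can be read from the gates, and $Z_T$ is the image of $A_T$ under a known affine map. The two signatures can therefore be computed and compared by Gaussian elimination. ∎
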